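\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\renewcommand{\labelenumi}{(\roman{enumi})}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\PP}{\mathbb P}
\newcommand{\Aff}{\mathbb A}
\newcommand{\FF}{\mathbb F}
\newcommand{\cC}{\mathcal C}
\newcommand{\cT}{\mathcal T}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\bg}{\mathbf g}
\newcommand{\wt}{\widetilde}

\begin{document}

\title{The signalizer functor theorem without the classification}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove, without the classification of the finite simple groups, that every signalizer functor on an elementary abelian $p$-group of rank at least $3$ is complete. The proof degenerates covers of curves in characteristic $p$. Combining the result with the classification, we prove Aschbacher's conjecture on the simple connectivity of $p$-subgroup complexes.
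\end{abstract}

\maketitle

\section{Introduction}

The purpose of this article is to prove the Signalizer Functor Theorem, for every prime and with no restriction on composition factors, independently of the classification of the finite simple groups.

To identify a finite group from its $p$-local subgroups, one has to control the $p'$-subgroups which are normalized by $p$-subgroups. The $3$-local identification of $\mathrm{PSU}_6(2)$ by Parker and Stroth \cite{PS} is typical. It belongs to the programme of determining the groups with a large $p$-subgroup (see \cite{MSS}, and \cite{HS} for fusion systems), and it assumes nothing about unknown simple sections. It crosses from the prime $3$ to the prime $2$ by showing that four quaternion groups, each found in the centralizer of a $3$-subgroup, generate a $2$-group \cite[Section 5]{PS}. The general question behind such a step is whether compatible $p'$-subgroups of different centralizers lie in a single $p'$-group. It is expressed by the following notion of Gorenstein.

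\begin{definition}
Let the elementary abelian $p$-group $A$ act on a finite group $G$. An \emph{$A$-signalizer functor} $\theta$ assigns to each $a\in A^\#$ an $A$-invariant $p'$-subgroup $\theta(a)$ of $C_G(a)$ in such a way that
$$\theta(a)\cap C_G(b)\le\theta(b)\quad\text{for all }a,b\in A^\#.$$
\end{definition}

Our main result is the following.

\begin{theorem}\label{main}
Suppose that $A$ is an elementary abelian $p$-group of order at least $p^3$ which acts on a finite group $G$, and that $\theta$ is an $A$-signalizer functor. Set $K=\langle\theta(a)\mid a\in A^\#\rangle$. Then $K$ is a $p'$-group and $C_K(a)=\theta(a)$ for all $a\in A^\#$.
\end{theorem}

When the groups $\theta(a)$ are soluble, this is due to Goldschmidt \cite{Go1,Go2} if $|A|\ge p^4$ or $p=2$, and to Glauberman \cite{Gl} in general. McBride \cite{Mc} proved it when the simple sections of the groups $\theta(a)$ are known simple groups, and Flavell \cite{Fl} gave a second proof, which also needs properties of the known simple groups. So the statement of Theorem~\ref{main} has been available as a consequence of the classification, and what is new is that this dependence is removed. Our proof uses neither the soluble case nor the Odd Order Theorem. The only group theory it needs is elementary coprime action.

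In particular, the standard method of removing $p'$-cores is now available at all primes without inductive hypotheses.

\begin{corollary}\label{cores}
Suppose that $A$ is an elementary abelian $p$-subgroup of a finite group $G$, that $|A|\ge p^3$, and that $C_G(a)$ is $p$-constrained for all $a\in A^\#$. Then $\langle O_{p'}(C_G(a))\mid a\in A^\#\rangle$ is a $p'$-group, and it is normalized by $N_G(B)$ for every non-cyclic $B\le A$.
\end{corollary}

Our second theorem identifies $K$ from the centralizers alone, with no finite ambient group given.

\begin{theorem}\label{amalgam}
Suppose that an elementary abelian $p$-group $A$ of order at least $p^3$ acts on a finite $p'$-group $K$. Then $K$ is the universal completion of the amalgam formed by the subgroups $C_K(B)$, $1\ne B\le A$. Equivalently, the poset of non-trivial $p$-subgroups of $K\rtimes A$ is simply connected.
\end{theorem}

For soluble $K$ this is due to Quillen \cite[Section 11]{Qu}. The case in which $K$ is the product of the $A$-conjugates of a simple group $L$ was conjectured by Aschbacher \cite{As}. He treated the cases in which $L$ is an alternating group, a Mathieu group or of Lie rank at least $2$, and Segev \cite{Se} treated many groups of Lie rank $1$. The conjecture is assumed in \cite{MP}, and we know of no earlier proof. Unlike Theorem~\ref{main}, Theorem~\ref{amalgam} does use the classification, through the description of the coprime automorphisms of simple groups.

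The paper is organized as follows. Section~2 collects the results that we quote. In Section~3 we consider a linear family of Artin--Schreier covers of the line with group $A$, together with their equivariant $K$-torsors. We attach a torsor to each tuple of elements of $K$, and we show that certain tuples give members of one irreducible family. In Section~4 the parameters go to infinity. Outside a set of directions of codimension at least $2$, each component of the limiting Artin--Schreier curve is fixed pointwise by some $a\in A^\#$. It then makes sense to ask whether the torsor reduces to $\theta(a)$ over that component. In Section~5 we show that the answer does not change along a line of such directions. The assumption $|A|\ge p^3$ is what provides the line. Theorem~\ref{main} follows in Section~6 from a connectedness theorem, and Section~7 contains the proof of Theorem~\ref{amalgam}.

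Three of the ideas are borrowed. Reading $p$-local information from the inertia groups of a stable reduction goes back to Raynaud's proof of Abhyankar's conjecture \cite{Ra}. The construction in Section~3 is a simple form of Harbater's patching \cite{Ha}. Proposition~\ref{moves} is modelled on the Conway--Parker argument for Hurwitz spaces \cite[Appendix]{FV}.

Groups act on the right. A \emph{hyperplane} of $A$ is a subgroup of index $p$. Curves may be disconnected, and a \emph{subcurve} is a union of irreducible components. Fibres of families are geometric fibres. A \emph{trait} is the spectrum of $\kappa[[\tau]]$, where $\kappa$ is algebraically closed of characteristic $p$. Every specialization of points of a variety is realized by a trait, and we replace traits by finite extensions whenever this is convenient.

\section{Preliminaries}

\begin{lemma}\label{coprime}
Let the elementary abelian $p$-group $A$ act on a finite $p'$-group $H$. Then
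\begin{enumerate}
\item $H=[H,A]C_H(A)$;
\item $H=\langle C_H(B)\mid B\le A,\ |A:B|\le p\rangle$; and
\item $C_{H/N}(A)=C_H(A)N/N$ for every $A$-invariant $N\trianglelefteq H$.
\end{enumerate}
\end{lemma}

\begin{proof}
See \cite[8.2.2, 8.2.7 and 8.3.4]{KS}.
\end{proof}

Given a signalizer functor $\theta$, a \emph{$\theta$-subgroup} is an $A$-invariant $p'$-subgroup $H$ such that $C_H(a)\le\theta(a)$ for all $a\in A^\#$. Each $\theta(a)$ is a $\theta$-subgroup.

\begin{lemma}\label{product}
If $H_1$ and $H_2$ are $\theta$-subgroups and $a\in A^\#$, then $H_1H_2\cap C_G(a)\subseteq\theta(a)$.
\end{lemma}

\begin{proof}
An element $g$ of this set has exactly $|H_1\cap H_2|$ factorizations $g=h_1h_2$ with $h_i\in H_i$. They are permuted by $a$, so one of them is fixed.
\end{proof}

We need three standard theorems of algebraic geometry.

\begin{theorem}\label{lifting}
\begin{enumerate}
\item For a proper scheme over a noetherian henselian local ring, restriction to the closed fibre is an equivalence on finite \'etale covers. In particular, it is a bijection on subsets which are both open and closed.
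\item The category of finite \'etale covers is unchanged by universal homeomorphisms. For a proper scheme over an algebraically closed field, it is unchanged by passing to a larger algebraically closed field.
\end{enumerate}
\end{theorem}

\begin{proof}
See \cite[Theorem 3.1]{Ar} and \cite[IX.4.10, X.1.8]{SGA}.
\end{proof}

Since (i) is an equivalence, it also lifts group actions on covers, and sections of covers over closed subschemes. By the usual limit argument, such data on one fibre of a proper family extend over an \'etale neighbourhood in the base, and two extensions agree on a smaller neighbourhood.

\begin{theorem}\label{stable}
Let $k$ be an algebraically closed field.
\begin{enumerate}
\item Let $T$ be a smooth projective curve over the algebraic closure of $k(\PP^N)$, with at least three marked points on each component. Let a finite group act on $T$, permuting the marked points. Then there are a normal projective variety $M$ and a generically finite surjection $M\to\PP^N$ such that $T$, with its group action, extends to a family of stable marked curves over $M$.
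\item A stable marked curve over a trait is determined by its generic fibre.
\item The quotient by a finite group of a semistable curve over a trait, with smooth generic fibre, is semistable. Smooth points map to smooth points.
\end{enumerate}
\end{theorem}

\begin{proof}
For (i) and (ii) see \cite{DM,Kn} and \cite[2.24]{dJ}. The action extends because $M$ is normal and isomorphism schemes of stable curves are finite. For (iii) see \cite[Proposition 10.3.48]{Li}.
\end{proof}

\begin{theorem}\label{connected}
Let $M$ be an irreducible projective variety over an algebraically closed field, and let $\varphi:M\to\PP^N$ be surjective. Then $\varphi^{-1}(\ell)$ is connected for every line $\ell$ in $\PP^N$.
\end{theorem}

\begin{proof}
See \cite[Theorem 2.1]{FL}.
\end{proof}

\begin{lemma}\label{specialize}
Let $\cC$ be a semistable curve over a trait. For a subcurve $D$ of the generic fibre, let $D'$ be the closed fibre of its closure. Then $D'$ is a subcurve, and it is connected if $D$ is. Moreover, $D_1'$ meets $D_2'$ if and only if $D_1$ meets $D_2$.
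\end{lemma}

\begin{proof}
We may assume that the components of the generic fibre are defined over the fraction field of the base ring $R$. The closure of $D$ is flat and proper over $R$, so the first assertion follows with Theorem~\ref{lifting}(i). If $D_1$ meets $D_2$, then $D_1'$ meets $D_2'$ by properness.

Conversely, suppose that the closures of two distinct components pass through a closed point. The complete local ring there is not a domain. So it is $R[[\xi,\eta]]/(\xi\eta)$, and its two components also meet on the generic fibre.
\end{proof}

\begin{lemma}\label{tangent}
Let $\cC$ be a stable marked curve over a trait, with smooth generic fibre. Let $\gamma$ be an automorphism of $\cC$ which fixes a point $t$ of the closed fibre $C$.
\begin{enumerate}
\item If $\gamma$ has $p'$-order and acts trivially on the cotangent space of $C$ at $t$, then it acts trivially on a component of the generic fibre.
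\item If $\gamma$ has order $p$ and all its fixed points on the generic fibre are marked, then it preserves each branch of $C$ at $t$ and acts trivially on the cotangent space.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $(O,\mathfrak m)$ be the complete local ring of $\cC$ at $t$. In (i), $\gamma$ is unipotent on every $O/\mathfrak m^i$, and so it is trivial on $O$.

In (ii), suppose that $\gamma$ interchanges two branches. Then $p=2$. Choose $\xi\in O$ which vanishes on one branch and is a parameter on the other. Then $\mathfrak m=(\tau,\xi,\xi^\gamma)$, so $\gamma$ acts trivially on $O/(\xi-\xi^\gamma)$. This ring has dimension $1$ and is finite over $\kappa[[\tau]]$. Hence $t$ is the specialization of a fixed point on the generic fibre. This is impossible, as marked points specialize to smooth points. So $\gamma$ preserves each branch. It acts on the cotangent line of a branch by a $p$-th root of unity, which must be $1$.
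\end{proof}

\section{Framed torsors and their classes}

Until the end of the proof of Theorem~\ref{main}, let $A$, $\theta$ and $K$ be as in that theorem, and set $\Gamma=K\rtimes A$ and $|A|=p^r$. Fix an integer $n\ge2$. Let $k$ be an algebraically closed field of characteristic $p$ containing elements $x_0,\dots,x_n$ which are algebraically independent over $\FF_p$.

Regard $V=A\otimes_{\FF_p}k$ as a vector group, and let $\wp:V\to V$ be the Frobenius map minus the identity. Thus $A=\ker\wp$, and in this context we write $A$ additively. Each $\chi\in\mathrm{Hom}(A,\FF_p)$ extends to a linear form on $V$. Set $W=V^{n+1}$, and for $u=(u_0,\dots,u_n)\in W$ define
$$f_u(x)=\sum_{j=0}^n\frac{u_j}{x-x_j}.$$
Let $W^\circ\subset W$ be the open set on which $\chi(u_j)\ne0$ for all $j$ and all $\chi\neq0$. For a geometric point $u$ of $W^\circ$, let $Y_u$ be the smooth projective curve defined by
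$$\wp(y)=f_u(x).$$
The group $A$ acts on $Y_u$ by translating $y$, and the cover $Y_u\to\PP^1$ is \'etale away from $x_0,\dots,x_n$. Each $\chi(f_u)$ with $\chi\ne0$ has a simple pole at $x_j$. So $Y_u$ is connected and has a single point above each $x_j$.

\begin{definition}
A \emph{framed torsor} on $Y_u$ is a finite \'etale cover $T\to Y_u$ together with
\begin{enumerate}
\item an action of $\Gamma$ on $T$ which lifts that of $\Gamma/K=A$ on $Y_u$ and in which $K$ acts regularly on every fibre; and
\item for $0\le j\le n$, a point $t_j$ above $x_j$ which is fixed by $A$.
\end{enumerate}
The \emph{marked points} of $T$ and of $Y_u$ are all the points above $x_0,\dots,x_n$.
\end{definition}

Let $\cY^\circ$ be the normalization of $\PP^1\times W^\circ$ in the cover $\wp(y)=f_u(x)$. The group $A$ is transitive on the fibres of $\cY^\circ\to\PP^1\times W^\circ$, and it fixes the marked points of $Y_u$. So the natural map $Y_u\to\cY^\circ_u$ is a universal homeomorphism, and by Theorem~\ref{lifting}(ii) we may regard framed torsors as covers of $\cY^\circ_u$. A \emph{family} of framed torsors over a $W^\circ$-scheme $U$ is an $A$-equivariant $K$-torsor on $\cY^\circ\times_{W^\circ}U$, with an $A$-equivariant section above each locus $x=x_j$.

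Let $F$ be an algebraic closure of $k(W)$. By Theorem~\ref{lifting}, a framed torsor $T$ on $Y_u$ extends to a family over an irreducible \'etale neighbourhood of $u$ in $W^\circ$. The generic fibre of this family is a framed torsor over $F$. Its orbit under $\mathrm{Aut}(F/k(W))$ depends only on $T$, and we call this orbit the \emph{class} of $T$.

\begin{lemma}\label{classes}
\begin{enumerate}
\item All the members of a family of framed torsors over a connected noetherian scheme have the same class.
\item Suppose that $\Omega\supseteq k$ is algebraically closed and that the coordinates of $u\in W(\Omega)$ are algebraically independent over $k$. Then a framed torsor on $Y_u$ is obtained from any given representative of its class by base change along some $k(W)$-embedding $F\to\Omega$.
\end{enumerate}
\end{lemma}

\begin{proof}
On an \'etale neighbourhood of a point of its base, a family agrees with the pull-back of the extension used to define the class at that point. So the class is locally constant. Part (ii) is immediate from the definition.
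\end{proof}

We now construct framed torsors by gluing. Fix an algebraically closed field $\kappa\supseteq k$ and a point $v\in W(\kappa)$ whose coordinates are algebraically independent over $k$. Working over $\kappa$, let $\cX$ be the blow-up of $\PP^1_x\times\Aff^1_\tau$ at the points $(x_j,0)$. Its fibre at $\tau=0$ consists of a central line $X_*$ and exceptional lines $X_0,\dots,X_n$. The strict transform of $x=x_j$ meets this fibre in a smooth point lying on $X_j$. The function $\tau/(x-x_j)$ is regular along $X_*$ and vanishes there.

Suppose that we are given subgroups $B_0,\dots,B_n$ of $A$ and a tuple $\bg=(g_0,\dots,g_n)$ with $g_j\in C_K(B_j)$. Let $\Sigma$ be the scheme of pairs $(\lambda,\eta)$ with
$$\lambda_j\in B_j\otimes\kappa,\qquad \eta_j\in(A/B_j)\otimes\kappa,\qquad
\wp(\eta_j)=\sum_{l\ne j}\frac{\lambda_l}{x_j-x_l}\pmod{B_j\otimes\kappa}$$
for $0\le j\le n$. It is a finite \'etale cover of the vector space of all $\lambda$. Let $\cY$ be the normalization of $\cX\times\Sigma$ in the cover $\wp(y)=f_{\lambda+\tau v}(x)$. Over the open set where $\tau\neq0$ and $\lambda+\tau v\in W^\circ$, it maps to the pull-back of $\cY^\circ$ by a universal homeomorphism.

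The locus $\tau=0$ in $\cY$ is the union of the preimages $Z_*,Z_0,\dots,Z_n$ of $X_*,X_0,\dots,X_n$. Modulo $B_j\otimes\kappa$, the function $f_{\lambda+\tau v}$ is regular at $X_*\cap X_j$, with value $\wp(\eta_j)$. Hence $\beta_j=y-\eta_j$ is a locally constant function from $Z_*\cap Z_j$ to $A/B_j$, and $A$ acts on it by translation. Take trivial $K$-torsors on $Z_*,Z_0,\dots,Z_n$, with $A$-equivariant sections $\sigma_*,\sigma_0,\dots,\sigma_n$, and glue them by the rule
\begin{equation}\label{glue}
\sigma_j=\sigma_*\,g_j^{\beta_j}\quad\text{on }Z_*\cap Z_j.
\end{equation}
This makes sense because $B_j$ centralizes $g_j$, and it is compatible with the action of $A$. We obtain an $A$-equivariant $K$-torsor on the locus $\tau=0$, which we frame above $x=x_j$ by $\sigma_j$.

For $s=(\lambda,\eta)\in\Sigma(\kappa)$, Theorem~\ref{lifting} lifts the fibre of this torsor at $s$ to $\kappa[[\tau]]$. The generic fibre of the lift is a framed torsor $T(\bg;s)$ on $Y_{\lambda+\tau v}$. When all the $B_j$ are trivial, $\bg$ is arbitrary, and we write $[\bg]$ for the class of $T(\bg;(0,0))$.

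\begin{lemma}\label{gluing}
\begin{enumerate}
\item The class of $T(\bg;s)$ depends only on the connected component of $\Sigma$ which contains $s$.
\item The class of $T(\bg;(0,\eta))$ is $[g_0^{b_0},\dots,g_n^{b_n}]$, where $b_j=-\eta_j\in A/B_j$.
\item $[hg_0,\dots,hg_n]=[g_0,\dots,g_n]$ for all $h\in K$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The glued torsor extends over an irreducible \'etale neighbourhood $U$ of $(s,0)$ in $\Sigma\times\Aff^1$. After shrinking $U$, the extension agrees with the glued torsor along $\tau=0$. It gives a family of framed torsors over a dense open subset of $U$, and this family contains $T(\bg;s')$ for all $s'$ near $s$. Now apply Lemma~\ref{classes}(i).

(ii) The normalization of $\cX$ in the cover $\wp(y)=f_{\tau v}(x)$ maps to the fibre of $\cY$ at $(0,\eta)$. Under this map, \eqref{glue} pulls back to the rule $\sigma_j=\sigma_*(g_j^{b_j})^y$.

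(iii) When $\lambda=0$, the function $y$ is locally constant on all of $Z_*$, with values in $A$. Replacing $\sigma_*$ by the equivariant section $\sigma_*(h^{-1})^y$ replaces each $g_j$ by $hg_j$.
\end{proof}

\begin{proposition}\label{moves}
Let $g_0,\dots,g_{n-1}\in K$ and $g\in K\cap\langle g_iAg_i^{-1}\mid 0\le i<n\rangle$. Then $[g_0,\dots,g_{n-1},1]=[g_0,\dots,g_{n-1},g]$.
\end{proposition}

\begin{proof}
Fix $i<n$, and take $B_i=A$ and the other $B_j$ trivial. Then $\Sigma$ is the cover of $V$ with group $A^n$ given by $\wp(\eta_j)=\lambda_i/(x_j-x_i)$ for $j\ne i$. Its quotients of degree $p$ are the Artin--Schreier covers defined by the linear forms
$$\sum_{j\ne i}\frac{\chi_j(\lambda_i)}{x_j-x_i},$$
where the $\chi_j\in\mathrm{Hom}(A,\FF_p)$ are not all zero. The elements $1/(x_j-x_i)$ are linearly independent over $\FF_p$, so these forms are non-zero. Hence none of these quotients splits, and $\Sigma$ is connected.

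By Lemma~\ref{gluing}(i) and (ii), in a tuple whose $i$-th entry is $1$ we may therefore conjugate the last entry by any $b\in A$ without changing the class. By Lemma~\ref{gluing}(iii), in any tuple we may replace $g_n$ by $g_i(g_i^{-1}g_n)^b$. If we identify $K$ with the set of left cosets of $A$ in $\Gamma$, this multiplies $g_nA$ on the left by $g_ib^{-1}g_i^{-1}$. A sequence of such moves takes $A$ to $gA$.
\end{proof}

\section{The structure of the fibres at infinity}

Set $N=\dim W$, and write $\PP^N=W\cup\PP(W)$, where $\PP(W)$ is the hyperplane at infinity. Fix a class of framed torsors, and apply Theorem~\ref{stable}(i) to a representative. We obtain a generically finite surjection
$$\varphi:M\to\PP^N$$
and a family of stable marked curves $\cC\to M$, with an action of $\Gamma$ and $A$-fixed sections $t_0,\dots,t_n$. We write $C_z$ for the fibre at a point $z$ of $M$, which need not be closed. For a fibre $C$ and $a\in A^\#$, define the closed subsets
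$$C^a=\{t\in C\mid ta=t\}\qquad\text{and}\qquad C^{[a]}=\{t\in C\mid ta\in tK\}.$$
We denote the stabilizer of a point $t$ in $K$ by $K_t$.

Call $u\in W$, or the point $[u]$ of $\PP(W)$,  \emph{immersive} if the $V$-valued form
$$\Phi_u(x)=\sum_{j=0}^n u_j\prod_{l\ne j}(x-x_l)^2,$$
regarded as a binary form of degree $2n$, has no zero on $\PP^1$. Equivalently, every $u_j$ is non-zero, and the $V$-valued differential $df_u$ vanishes at no point of $\PP^1\setminus\{x_0,\dots,x_n\}$. The next lemma is the only place where we need $r\ge3$ rather than $r\ge2$.

\begin{lemma}\label{line}
\begin{enumerate}
\item If $\lambda_1,\dots,\lambda_n\in V(k)$ are non-zero, then $(\lambda_0,\dots,\lambda_n)$ is immersive for some $\lambda_0\in V(k)$.
\item Every immersive point of $\PP(W)(k)$ lies on a line of $\PP(W)$ which consists of immersive points.
\end{enumerate}
\end{lemma}

\begin{proof}
In (i), each $x\in\PP^1$ excludes at most one value of $\lambda_0$, so the excluded values lie on a curve in $V$.

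For each $x\in\PP^1$, the linear map $u\mapsto\Phi_u(x)$ is onto $V$. Hence the non-immersive points form a closed subset of $\PP(W)$ of codimension at least $r-1\ge2$. A general line through a given point outside this subset misses it.
\end{proof}

\begin{proposition}\label{singular}
Let $z\in M$ and $C=C_z$. Suppose that $\varphi(z)$ is an immersive point of $\PP(W)$ and that $K_t$ is a $p'$-group for all $t\in C$. Then $C=\bigcup_{a\in A^\#}C^{[a]}$.
\end{proposition}

\begin{proof}
Pull $\cC$ back to a trait whose closed point maps to $z$ and whose generic point maps to the generic point of $M$. In this proof $\kappa$ denotes its residue field and $L$ its fraction field, with absolute value $|\cdot|$. Let $u\in W(L)$ be the image of the generic point. Then $u=\Lambda u'$, where $|\Lambda|>1$ and $u'$ is integral with immersive reduction $\bar u$.

The quotients $\cC/K$ and $\cC/\Gamma$ are semistable models of $Y_u$ and $\PP^1$. By Lemma~\ref{tangent}(i), $K$ acts freely at the generic points of $C$, so $\cC\to\cC/K$ is \'etale in codimension one. Therefore the dualizing sheaf of $\cC/K$, twisted by the marked sections, pulls back to the corresponding sheaf on $\cC$. It follows that it is ample, and so $\cC/K$ is a stable marked curve. Let $E$ be a component of its closed fibre. It suffices to show that some $a\in A^\#$ acts trivially on $E$.

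The closed fibre of $\cC/\Gamma$ is a tree of projective lines, each given by the Gauss valuation of $L(x)$ for some coordinate $\xi$. Either we can take $\xi=x$, or the line corresponds to a disc $|w-c|\le|\rho|$ and $\xi=(w-c)/\rho$. In the second case $|c|,|\rho|<1$, and $w$ is the parameter $x-c_0$ or $1/x$ at a point $c_0\in\PP^1(\kappa)$. The lines which meet such a line at finite values of $\xi$ correspond to proper subdiscs of its disc.

Expanding $f_u$ in $\xi$ gives
\begin{equation}\label{expand}
f_u=\gamma+\sigma(h+\varepsilon).
\end{equation}
Here $\gamma\in V(L)$, the term $\varepsilon$ has Gauss norm less than $1$, and $\sigma\in L$ and $h\in V\otimes\kappa(\xi)$ are as follows.
\begin{itemize}
\item[(a)] If $\xi=x$, then $\sigma=\Lambda$ and $h=f_{\bar u}$.
\item[(b)] If $c_0=x_j$ and $|\rho|\ge|c|$, then we may take $c=0$, and $\sigma=\Lambda/\rho$ and $h=\bar u_j/\xi$.
\item[(c)] If $c_0=x_j$ and $|\rho|<|c|$, then $\sigma=\Lambda\rho/c^2$ and $h=-\bar u_j\xi$.
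\item[(d)] If $c_0$ is none of the $x_j$, then $\sigma=\Lambda\rho$ and $h=(df_{\bar u}/dw)(c_0)\,\xi$.
\end{itemize}
As $\bar u$ is immersive, $dh\ne0$ in every case. After extending $L$ and translating $y$, we may assume that $\gamma=0$.

Suppose first that $|\sigma|>1$ for the line below $E$. Choose $\chi\in\mathrm{Hom}(A,\FF_p)$ with $d\chi(h)\ne0$. By \eqref{expand}, the function $\chi(y)/\sigma^{1/p}$ reduces on $E$ to a $p$-th root of $\chi(h)$. So $\kappa(E)$ is inseparable over $\kappa(\xi)$. Hence the inertia group of $E$ in $A$ is non-trivial, as required.

It remains to show that no line has $|\sigma|\le1$. Such a line is of type (c) or (d). Its disc contains none of the $x_j$, and every subdisc also has $|\sigma|\le1$. Choose such a line with $|\rho|$ minimal, and let $E$ lie above it. The line has no node or marked point at a finite value of $\xi$. By Lemma~\ref{tangent}(ii), nodes of $\cC/K$ map to nodes of $\cC/\Gamma$, so the same is true of $E$.

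By \eqref{expand}, $E$ is birational to a component of the curve $\wp(\bar y)=e\xi$ for some $e\in V(\kappa)$. This curve is a smooth one-dimensional subgroup of $V\times\mathbb G_a$. So its components are affine lines, and they are finite over the $\xi$-line. Hence the normalization of $E$ is a projective line with only one point above $\xi=\infty$. This contradicts the stability of $\cC/K$.
\end{proof}

Now let $a_1,\dots,a_n\in A^\#$, and let $\bg=(1,g_1,\dots,g_n)$ with $g_j\in C_K(a_j)$. We say that a fibre $C$ is a \emph{star of type $\bg$} if it has connected $A$-invariant subcurves $D_0,\dots,D_n$ such that $t_j\in D_j$, $C=\bigcup_jD_jK$ and, for $i\le j$ and $g\in K$,
\begin{equation}\label{star}
D_ig\cap D_j\ne\emptyset\iff
(i=j\text{ and }g=1)\ \text{ or }\ (i=0<j\text{ and }g\in g_j^A).
\end{equation}

\begin{proposition}\label{stars}
Suppose that the class defining $M$ is $[\bg]$ and that $\lambda=(\lambda_0,a_1,\dots,a_n)\in W(k)$. Then there is a closed point $z\in M$ such that $\varphi(z)=[\lambda]\in\PP(W)$ and $C_z$ is a star of type $\bg$.
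\end{proposition}

\begin{proof}
Use the construction of Section~3 with $B_0=A$ and $B_j=\langle a_j\rangle$ for $j\ge1$. Choose $\omega\in\kappa$ transcendental over $k$. The component of $\Sigma$ through $(0,0)$ contains a point $s$ above $\omega\lambda$. By Lemma~\ref{gluing}, $T=T(\bg;s)$ has class $[\bg]$.

The coordinates of $\omega\lambda+\tau v$ are algebraically independent over $k$, since the top homogeneous part of a relation between them would vanish at $v$. Lemma~\ref{classes}(ii) and the properness of $M$ now give a finite extension $R$ of $\kappa[[\tau]]$ and a map $\mathrm{Spec}\,R\to M$ for which $\cC_R$ is the stable model of $T$. Let $e\in M$ be the image of the closed point. Then $\varphi(e)$ is the generic point of the line $k\lambda$, so $e$ specializes to a closed point $z$ above $[\lambda]$. By Lemma~\ref{specialize}, it suffices to show that $C=C_e$ is a star of type $\bg$.

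Let $\cT$ and $\overline{\cT}$ be the normalizations in $T$ of $\cX_R$ and $\PP^1_R$ respectively. The closed fibre of $\cT$ is the pull-back of the torsor defined by \eqref{glue}. The stable model of $(\PP^1;x_0,\dots,x_n)$ is $\PP^1_R$, so it is dominated by $\cC_R/\Gamma$. Hence there are $\Gamma$-equivariant proper birational maps
$$\cC_R\longrightarrow\overline{\cT}\longleftarrow\cT,$$
and they have connected fibres by Zariski's Main Theorem.

Set $P_j=\{x_j\}$ for $j\ge1$ and $P_0=\PP^1_\kappa\setminus\{x_1,\dots,x_n\}$. The two maps give a bijection between the connected components of the preimages of $P_j$ in $C$ and in $\cT$. These bijections preserve the relation that the closure of a component above $P_0$ meets a component above $P_j$.

The preimage of each $P_j$ in $\cT/K$ is connected, because $A$ permutes its connected components transitively and fixes a point of it. So for $j\ge1$ the components above $P_j$ in $\cT$ are the $K$-translates of the image of $\sigma_j$. As $g_0=1$, the sections $\sigma_*$ and $\sigma_0$ combine into one section above $P_0$, and its $K$-translates are the components there. Thus, in $C$ also, $K$ permutes the components above each $P_j$ regularly.

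Let $D_j$ be the closure in $C$ of the component above $P_j$ which contains $t_j$. It is connected and $A$-invariant, and $C=\bigcup_jD_jK$. Now \eqref{glue} gives \eqref{star}, except possibly when $i=j=0$.

Let $j\ge1$. On a component of $C$ which dominates $\PP^1_\kappa$, the function $y$ modulo $B_j\otimes\kappa$ is regular at the smooth points above $x_j$. As $A/B_j\neq1$ translates it, no such point is fixed by $A$. Hence $D_j\ne\{t_j\}$, and $D_j$ is a subcurve. Finally, a point of $D_0\cap D_0g$ with $g\ne1$ would also lie on a translate of some $D_j$ with $j\ge1$. It would then lie on three components of a nodal curve, which is impossible.
\end{proof}

\section{Atlases on the fibres}

We continue with the family $\cC\to M$ of Section~4, and we now bring in $\theta$.

\begin{definition}
An \emph{atlas} on a fibre $C$ is a finite collection of pairs $(S_i,H_i)$, where $H_i\le K$ is a $\theta$-subgroup and $S_i$ is an $H_iA$-invariant subcurve of $C$, such that
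\begin{enumerate}
\item $C=\bigcup_iS_iK$, and each of $t_0,\dots,t_n$ lies in some $S_i$; and
\item if $g\in K$ and $S_ig\cap S_j\ne\emptyset$, then $g\in H_iH_j$.
\end{enumerate}
\end{definition}

Given an atlas and $a\in A^\#$, define
$$\Theta_a=\bigcup_i\,(S_i\cap C^a)\,\theta(a).$$
This is a closed $\theta(a)A$-invariant subset of $C^a$ which contains $t_0,\dots,t_n$.

\begin{lemma}\label{theta}
Suppose that $C$ has an atlas, and let $a,b\in A^\#$. Then
\begin{enumerate}
\item $K_t$ is a $p'$-group for every $t\in C$;
\item $C^{[a]}$ is the disjoint union of the sets $\Theta_ag$, where $g$ runs over a right transversal to $\theta(a)$ in $K$;
\item if $g\in K$ and $\Theta_ag\cap\Theta_b\ne\emptyset$, then $g\in\theta(a)\theta(b)$; and
\item $\Theta_a\cap C^b\subseteq\Theta_b$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $t\in S_i$, then $K_t\le H_i$ and $S_i\cap tK=tH_i$. This gives (i). As $|tH_i|$ is prime to $p$, it also gives the following.
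\begin{quote}
$(*)$ A subgroup of $A$ which preserves a $K$-orbit on $C$ fixes a point of that orbit lying in some $S_i$.
\end{quote}
Hence $C^{[a]}=\Theta_aK$.

Next suppose that $b$ fixes both $t$ and $tg$, where $g\in K$. We claim that $b$ centralizes $g$. Realize $C$ as the closed fibre over a trait whose generic point maps to that of $M$. By Lemma~\ref{tangent}(ii), $b$ acts trivially on the cotangent space of $C$ at $t$, and hence so does $[K_t,b]\le K_t$. So $[K_t,b]=1$ by (i) and Lemma~\ref{tangent}(i). Now $tg=tgb=tg^b$, so $g^b=mg$ with $m\in K_t$. Applying $b$ a total of $p$ times gives $m^p=1$. So $m=1$, as claimed.

By the claim and Lemma~\ref{product}, if $t\in S_i\cap C^a$ and $tg\in S_j\cap C^a$, then $g\in H_iH_j\cap C_K(a)\subseteq\theta(a)$. This proves (ii).

Finally, suppose that $t\in\Theta_a$ and that $b$ preserves $tK$. By $(*)$, this orbit contains a point $t'\in\Theta_a\cap\Theta_b$, and by (ii), $t=t'h$ with $h\in\theta(a)$. If $tg\in\Theta_b$, then $hg\in\theta(b)$ by (ii), and this proves (iii). If $b$ fixes $t$, then $h\in\theta(a)\cap C_K(b)\le\theta(b)$ by the claim, and this proves (iv).
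\end{proof}

\begin{proposition}\label{transport}
Let $\ell$ be a line of immersive points in $\PP(W)$. If $C_z$ has an atlas for one closed point $z$ of $\varphi^{-1}(\ell)$, then $C_z$ has an atlas for every closed point $z$ of $\varphi^{-1}(\ell)$.
\end{proposition}

\begin{proof}
By Theorem~\ref{connected}, any two closed points of $\varphi^{-1}(\ell)$ are joined by a chain of irreducible curves in $\varphi^{-1}(\ell)$. So it suffices to pull $\cC$ back to a trait mapping into $\varphi^{-1}(\ell)$, and to show that the generic fibre $C_1$ has an atlas if and only if the closed fibre $C_0$ does. An atlas on $C_1$ specializes to an atlas on $C_0$ by Lemma~\ref{specialize}.

Suppose that $C_0$ has an atlas. The stabilizer of a point of $C_1$ is contained in that of its specialization. So Lemma~\ref{theta}(i) and Proposition~\ref{singular} show that every component of $C_1$ lies in $C_1^{[a]}$ for some $a\in A^\#$.

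Let $\cC^{[a]}$ be the union of the fixed loci in $\cC$ of the elements of $aK$. It is proper over the trait, and its fibres are $C_0^{[a]}$ and $C_1^{[a]}$. By Theorem~\ref{lifting}(i), the partition in Lemma~\ref{theta}(ii) lifts uniquely to a partition of $\cC^{[a]}$ into open and closed sets $\widehat\Theta_ag$. By uniqueness, $\widehat\Theta_a$ is $\theta(a)A$-invariant. It also contains the sections $t_0,\dots,t_n$.

Let $S_a$ be the union of the components of $C_1$ which lie in $\widehat\Theta_a$. A component of $C_1$ contained in $C_1^{[a]}$ lies in exactly one of the sets $\widehat\Theta_ag$. Hence $C_1=\bigcup_aS_aK$, and each $t_j$ lies in some $S_a$. If $S_ag$ meets $S_b$, then the closed set $\widehat\Theta_ag\cap\widehat\Theta_b$ is non-empty, and so it meets $C_0$. Then $g\in\theta(a)\theta(b)$ by Lemma~\ref{theta}(iii). Thus the pairs $(S_a,\theta(a))$ form an atlas on $C_1$.
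\end{proof}

\begin{proposition}\label{test}
Suppose that $\varphi(z)$ is an immersive point of $\PP(W)$ and that $C=C_z$ is a star of type $(1,g_1,\dots,g_n)$, where $g_j\in C_K(a_j)$. Then $C$ has an atlas if and only if $g_j\in\theta(a_j)$ for $1\le j\le n$.
\end{proposition}

\begin{proof}
If $g_j\in\theta(a_j)$ for all $j$, then by \eqref{star} the pairs $(D_0,1)$ and $(D_j\theta(a_j),\theta(a_j))$, $j\ge1$, form an atlas.

Conversely, suppose that $C$ has an atlas, and let $t\in D_j$. By Lemma~\ref{theta}(i) and Proposition~\ref{singular}, $ta=tg$ for some $a\in A^\#$ and $g\in K$. As $ta\in D_j$, \eqref{star} gives $g=1$. So $D_j$ is covered by the two sets
$$\Theta=\bigcup_{a\in A^\#}\Theta_a\qquad\text{and}\qquad\bigcup_{a\in A^\#}(C^a\setminus\Theta_a).$$
They are closed by Lemma~\ref{theta}(ii) and disjoint by Lemma~\ref{theta}(iv). Since $D_j$ is connected and contains $t_j$, we have $D_j\subseteq\Theta$ for $0\le j\le n$.

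For $j\ge1$, the curve $D_0g_j$ meets $D_j$. So $g_j\in\theta(a)\theta(b)$ for some $a,b\in A^\#$, by Lemma~\ref{theta}(iii). As $a_j$ centralizes $g_j$, Lemma~\ref{product} gives $g_j\in\theta(a_j)$.
\end{proof}

\section{Proof of Theorem~\ref{main}}

The subgroup $\theta(A)=\theta(a)\cap C_G(A)$ does not depend on $a\in A^\#$, and it normalizes
$$K_0=\langle[\theta(a),A]\mid a\in A^\#\rangle.$$
So $K=K_0\theta(A)$ by Lemma~\ref{coprime}(i).

Let $(a_1,g_1),\dots,(a_{n-1},g_{n-1})$ list all the pairs $(b,h)$ with $b\in A^\#$ and $h\in\theta(b)$, and put $g_0=1$. We use the previous sections with this value of $n$. Observe that $K_0\le\langle g_iAg_i^{-1}\mid 0\le i<n\rangle$.

Fix $a\in A^\#$ and $g\in C_{K_0}(a)$, and put $a_n=a$. By Proposition~\ref{moves}, the tuples
$$\bg=(1,g_1,\dots,g_{n-1},1)\qquad\text{and}\qquad\bg'=(1,g_1,\dots,g_{n-1},g)$$
define the same class. Let $\cC\to M$ be the family attached to this class. By Lemma~\ref{line}, there are an immersive $\lambda=(\lambda_0,a_1,\dots,a_n)$ and a line $\ell$ of immersive points through $[\lambda]$. By Proposition~\ref{stars}, there are closed points $z,z'\in\varphi^{-1}([\lambda])$ such that $C_z$ and $C_{z'}$ are stars of types $\bg$ and $\bg'$ respectively.

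Proposition~\ref{test} shows that $C_z$ has an atlas. Hence $C_{z'}$ has an atlas by Proposition~\ref{transport}, and Proposition~\ref{test} now gives $g\in\theta(a)$. Thus $C_{K_0}(a)\le\theta(a)$, and so
$$C_K(a)=C_{K_0}(a)\theta(A)=\theta(a).$$
Finally, $|K|\equiv|C_K(a)|\not\equiv0\pmod p$. This proves Theorem~\ref{main}.\qed

\begin{proof}[Proof of Corollary~\ref{cores}]
Set $\theta(a)=O_{p'}(C_G(a))$. Then $\theta(a)\cap C_G(b)$ is a normal $p'$-subgroup of the centralizer of $a$ in the $p$-constrained group $C_G(b)$. So it lies in $\theta(b)$ by \cite[8.2.12]{KS}, and Theorem~\ref{main} applies. If $B\le A$ is non-cyclic, then Lemma~\ref{coprime}(ii) gives $K=\langle\theta(b)\mid b\in B^\#\rangle$, which is normalized by $N_G(B)$.
\end{proof}

\section{Proof of Theorem~\ref{amalgam}}

The following lemma is our only use of the classification.

\begin{lemma}\label{known}
Let $L$ be a non-abelian simple $p'$-group, let $B_0\le\mathrm{Aut}(L)$ be an elementary abelian $p$-group, and set $L_0=C_L(B_0)$. Then $|B_0|\le p$, and $L$ has a $B_0$-invariant Sylow subgroup $X$ such that $L=\langle X^{L_0}\rangle$ and $L_0=\langle(X\cap L_0)^{L_0}\rangle$.
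\end{lemma}

\begin{proof}
If $B_0=1$, take any non-trivial Sylow subgroup. Otherwise, $L$ is of Lie type, and $B_0$ has order $p$ and is conjugate to a group of field automorphisms \cite[Theorem 7.1.2]{GLS}. Take $X$ to be the standard maximal unipotent subgroup. It is conjugate to the opposite subgroup $X^-$ by an element of $L_0$, and $L=\langle X,X^-\rangle$. By Lemma~\ref{coprime}(iii), $L_0$ is the image of the universal group over the fixed field. So it is generated by $X\cap L_0$ and $X^-\cap L_0$.
\end{proof}

Now let $A$ and $K$ be as in Theorem~\ref{amalgam}. The group $K$ acts on the poset of non-trivial $p$-subgroups of $K\rtimes A$. The contractible poset of non-trivial subgroups $B$ of $A$ is a strict fundamental domain, and the stabilizer of $B$ is $C_K(B)$. So the two forms of the theorem are equivalent by \cite[Corollary II.12.21]{BH}.

Let $\wt K$ be the universal completion, and identify each $C_K(B)$ with its image in $\wt K$. By Lemma~\ref{coprime}(ii), $\wt K$ maps onto $K$ and is generated by the groups $C_K(B)$ with $B$ a hyperplane of $A$. Any two hyperplanes intersect non-trivially. We prove that $\wt K\cong K$ by induction on $|K|$.

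\medskip\noindent\emph{Step 1: reduction to a product of simple groups.}
Suppose that $J$ is an $A$-invariant normal subgroup of $K$ with $1<J<K$. Let $J^*\le\wt K$ be generated by the groups $C_J(B)$, $1\neq B\le A$. By induction, $|J^*|\le|J|$. For hyperplanes $B$ and $B'$, the group $C_K(B')$ conjugates $C_J(B)$ into $C_J(B\cap B')$. So $J^*$ is normal in $\wt K$. By Lemma~\ref{coprime}(iii), $\wt K/J^*$ is a completion of the amalgam for $K/J$. Hence $|\wt K|\le|K|$ by induction, and we are done. The theorem is also clear if some $a\in A^\#$ centralizes $K$.

So we may assume that $A$ is faithful on $K$ and that no such $J$ exists. Then $K$ is non-abelian by Lemma~\ref{coprime}(ii). Thus $K$ is the direct product of the $A$-conjugates of a simple group $L$, and $B_0=N_A(L)$ is faithful on $L$. Take $X$ as in Lemma~\ref{known}, and set $\widehat X=\langle X^A\rangle$.

For $b\notin B_0$, the group $C_K(b)$ is a direct product of copies of $L$, one for each orbit of $\langle b\rangle$ on the simple factors of $K$. Every hyperplane contains such an element $b$. So these groups generate $\wt K$, and $\wt K$ is perfect.

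\medskip\noindent\emph{Step 2: central product decompositions.}
Let $B$ be a hyperplane containing $B_0$. For an orbit $P$ of $B$ on the simple factors, let $K_P$ be the product of its members, and set $\widehat X_P=\widehat X\cap K_P$ and
$$N_P=\langle C_{K_P}(b)\mid b\in B^\#\rangle\le\wt K.$$
The groups $N_P$ generate $\wt K$, because $B$ meets every hyperplane non-trivially. We claim that $[N_P,N_Q]=1$ for distinct orbits $P$ and $Q$.

Let $b,b'\in B^\#$. The theorem holds for $\widehat X$ by induction. Hence $C_{\widehat X_P}(b)$ and $C_{\widehat X_Q}(b')$ commute in $\wt K$. The group $C_{K_P}(B)$ is contained in $C_{K_P}(b)$, and it centralizes $C_{K_Q}(b')$ inside $C_K(b')$. It is a diagonal copy of $L_0$, so by Lemma~\ref{known} the conjugates of $C_{\widehat X_P}(b)$ under it generate $C_{K_P}(b)$. Therefore $C_{K_P}(b)$ commutes with $C_{\widehat X_Q}(b')$. Conjugating by $C_{K_Q}(B)$ in the same way, we see that it commutes with $C_{K_Q}(b')$. This proves the claim.

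\medskip\noindent\emph{Step 3: $\wt K$ is finite.}
As $\wt K$ is perfect, $\wt K/Z(\wt K)$ has trivial centre. By Step~2, each hyperplane $B\ge B_0$ decomposes this quotient as the direct product of the images of the $N_P$. Finitely many direct decompositions of a group with trivial centre have a common refinement. Let $\psi$ be the projection of $\wt K$ onto one factor of this refinement. Then, for each $B$, $\psi$ is trivial on all but at most one of the $N_P$.

Let $b\notin B_0$. Any two orbits of $\langle b\rangle$ on the simple factors lie in different orbits of some hyperplane containing $\langle b\rangle B_0$. So $\psi$ is non-trivial on at most one simple factor of $C_K(b)$. If $B_1$ is a complement to $B_0$ in $A$ which contains $b$, then $C_K(B_1)$ projects onto each simple factor of $C_K(b)$. Hence $\psi(C_K(b))=\psi(C_K(B_1))$.

Any two complements to $B_0$ intersect non-trivially, so this finite group is independent of $b$. It is therefore equal to $\psi(\wt K)$. Thus $\wt K/Z(\wt K)$ is finite, and the perfect group $\wt K$ is finite by Schur's Theorem.

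\medskip\noindent\emph{Step 4: conclusion.}
The group $A$ acts on the finite group $\wt K$, and $a\mapsto C_K(a)$ is an $A$-signalizer functor on it. By Theorem~\ref{main}, $\wt K$ is a $p'$-group and $C_{\wt K}(a)=C_K(a)$ for all $a\in A^\#$. So every $a\in A^\#$ has trivial centralizer in the kernel of $\wt K\to K$. By Lemma~\ref{coprime}(ii) this kernel is trivial, and Theorem~\ref{amalgam} is proved.\qed

\end{document}
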